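# Lyapunov instability of almost every real-analytic elliptic equilibrium point in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold conjectured that a generic elliptic equilibrium point of a real-analytic Hamiltonian with $n\ge 3$ degrees of freedom is Lyapunov unstable, unless its quadratic part is definite. We prove this for $n\ge 35$, genericity being understood in the sense of measure: for almost every frequency vector with components of both signs, instability holds for almost every choice of the higher order terms. Neither convexity nor integrability is assumed. In particular, these equilibria are doubly exponentially stable and yet unstable.

## 1. Introduction

This paper is about the Lyapunov stability of elliptic equilibrium points. We show that, in sufficiently many degrees of freedom, a typical real-analytic equilibrium is stable only when conservation of energy forces it to be. We first recall the problem and what is known about it.

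### 1.1. Stability of elliptic equilibrium points

On $\mathbb R^{2n}$ we use complex symplectic coordinates $z_1,\dots,z_n$, with actions $I_j=|z_j|^2$, and we consider real-analytic Hamiltonians
$$H=\omega\cdot I+O_3(z,\bar z).$$
The origin is *Lyapunov stable* if orbits starting close enough to it remain forever in any prescribed neighborhood. This is the case when the $\omega_j$ have the same sign, and generically when $n=2$ [A61, M].

For any $n$, escape is very slow. Let $t^*(r)$ be the first time at which an orbit starting in the ball of radius $r$ leaves the ball of radius $2r$. Extending [MG], Bounemoura, Fayad and Niederman [BFN] proved that if $\omega$ is Diophantine with exponent $\tau_0$, then
$$t^*(r)\ge \exp\exp\big(cr^{-1/(\tau_0+1)}\big)\tag{1.1}$$
for small $r$, under a condition of full measure on a finite jet of $H$. This leaves open whether $t^*(r)$ is finite.

### 1.2. Arnold's conjecture

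**Conjecture** (Arnold [A94]). *If $n\ge3$ and $\omega$ has components of both signs, the origin is Lyapunov unstable for a generic analytic $H$.*

In the smooth category, Douady [D] proved that instability is dense. A generic result at certain resonant frequencies, under a convexity assumption, was announced in [KMV].

The first non-resonant analytic examples are due to Fayad [F]. The closest result to ours is that of Fayad, Paradela, Saprykina and Seara [FPSS]: for $n\ge5$, a non-degenerate *integrable* analytic Hamiltonian can be approximated by unstable ones. As they explain, this would give density of instability if combined with a density theorem for locally integrable Hamiltonians announced by Krikorian. In these works the unstable Hamiltonian is specially constructed. To our knowledge, instability of typical analytic equilibria was not known in any dimension.

### 1.3. Main results

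We begin with some notation.

- Given a real-analytic $H_0=O_3(z,\bar z)$ and $\varepsilon>0$, we set
$$H=\omega\cdot I+H_0+\varepsilon\sum_{|m|+|m'|\ge3}\frac{\xi_{m,m'}}{(|m|+|m'|)!}\,z^m\bar z^{m'}.\tag{1.2}$$
Here $\xi_{m',m}=\overline{\xi_{m,m'}}$. Apart from this, the coefficients are independent and uniformly distributed in the unit disc (in $[-1,1]$ if $m=m'$). The sum is an entire function. The norm of an integer vector is its $\ell^1$ norm.

- Let $\tau=2n(n+1)$ and $\kappa=10\tau$. A *whiskered torus* is an invariant torus $T$ with two properties. Its flow is $C^\kappa$-conjugate to a linear flow which is Diophantine with exponent $\tau$. It is Lagrangian in a locally invariant, symplectic, $2\kappa$-normally hyperbolic manifold. Its *whiskers* $W^u(T)$ and $W^s(T)$, the unions of the strong leaves of its points, are Lagrangian.

- We write $T\to T'$ if $W^s(T)$ is contained in the closure of $W^s(T')$. This relation is transitive. We write $T\sim T'$, and call the tori *equivalent*, if it holds in both directions.

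- At a homoclinic point $z$ of $T$, write the germs of the two whiskers as graphs in a Darboux chart. Let $\Delta$ be the difference of their generating functions on a section transverse to the flow. Critical points of $\Delta$ are homoclinic points, and differences of critical values do not depend on the chart. We say that $H$ has *property (I)* if no such $z$, for any whiskered torus, is accumulated by critical points with critical value $\Delta(z)$.

**Theorem A.** *Let $n\ge35$. There is a set of full Lebesgue measure in $\mathbb R^n$ such that, if $\omega$ belongs to it and has components of both signs, then for every $H_0$ and every $\varepsilon>0$ the origin is almost surely Lyapunov unstable for (1.2). More precisely, it lies in the closure of the stable manifold of an invariant torus not containing it.*

For such $\omega$, fix a complex ball and consider the Hamiltonians bounded and holomorphic on it with quadratic part $\omega\cdot I$. Theorem A says that instability is prevalent in this space in the sense of [HSY], and in particular dense. Together with [BFN] it gives the following.

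**Corollary.** *For $n\ge35$ and almost every $\omega$ with components of both signs, almost surely $t^*(r)$ is finite and satisfies (1.1) for all small $r$.*

Theorem A is the combination of two statements.

**Theorem B.** *Under the assumptions of Theorem A, almost surely the following holds. If $H$ has property (I), there are mutually equivalent whiskered tori $T_t$, $t\ge t_0$, which do not contain the origin and converge to it.*

**Theorem C.** *For all $\omega$, $H_0$ and $\varepsilon>0$, property (I) holds almost surely.*

*Proof of Theorem A.* Since $T_t\to T_{t_0}$, the closure of $W^s(T_{t_0})$ contains every $T_t$, hence the origin. ∎

### 1.4. Comments, open questions and prospects

The underlying mechanism is Arnold's transition chain [A64]. The use of extra actions to select a resonance comes from [F, FPSS]. There they are conserved parameters of a specially built Hamiltonian, whereas here $H$ is given and these actions move along the chain. The proof of Theorem C combines two known devices: analytic approximation of localized perturbations [Z, GT], and a dimension count of the kind used in [CY, BC].

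We do not prove the whole conjecture. The bound $35$ comes from the number of auxiliary variables, and we have not optimized it.

**Question 1.** Does Theorem A hold for $3\le n\le 34$? Does it hold for every non-resonant $\omega$ with components of both signs?

**Question 2.** Is instability also generic in the sense of Baire?

## 2. Resonances and normal forms

### 2.1. Heuristic description and plan of the proof

This subsection is not used in the proofs.

We travel on the level $H=0$ along resonances. As $\omega$ is non-resonant, the resonances must change infinitely often on the way to the origin. There are three difficulties.

The first is that a resonance is usually crossed by others of comparable strength, and without convexity we cannot pass such crossings. However, the harmonic $e^{il\cdot\theta}$ carries the factor $\prod I_j^{|l_j|/2}$. Making some actions very small therefore changes the norm in which resonances compete. At each scale we can try many norms, and for one of them three resonances dominate all the others (§2.3). One of the three gives a pendulum. The other two, the *rotors*, force it.

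The second difficulty is that the KAM tori along a resonance are separated by gaps; see [DLS16] for another approach to this problem. Our two rotors allow heteroclinic jumps along one family of curves in action space, and these jumps are much longer than the gaps. Each such curve carries KAM tori. To pass from a curve to its neighbors, arbitrarily small jumps then suffice, and property (I) provides them (§3). Thus no exponentially small splitting has to be estimated.

The third difficulty is to replace one triple of resonances by the next. We do so at a point where all six hold, by using small actions to strengthen the new pendulum and weaken the old one (§4).

### 2.2. Constants and generic conditions

Exponents denoted by $C$ depend only on $n$. We choose, in this order:

- an integer $P$, large in terms of $n$, and $M=10P^4$;
- a degree of smoothness $r$, large in terms of $P$;
- small constants $\delta$ and $\lambda_0$ (§§3–4);
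- a small rational number $\eta$.

The scale $t$ is then large. Implied constants do not depend on $t$, and those in $O(\eta)$ do not depend on $\eta$.

Let $h_0(I)=\omega\cdot I+\frac12AI\cdot I+\cdots$ be the Birkhoff normal form of a large order $N_0=N_0(n)$. The coefficient of $I^m$ is a non-zero multiple of $\xi_{m,m}$ plus a function of coefficients of lower degree. Hence a property of almost every polynomial $h_0$ holds almost surely for almost every $\omega$, whatever $H_0$ and $\varepsilon$.

We divide the indices $1,\dots,n$ into four classes:

- six *control* indices;
- six *label* indices;
- fifteen *search* indices, in five groups of three;
- $n_a=n-27\ge8$ *active* indices, on which $\omega$ takes both signs.

Resonances are indexed by two triples, $X=\{x,1,2\}$ and $Y=\{y,3,4\}$. The pendula are $x$ and $y$, and the rotors are $1,2,3,4$. Each of the six owns one control index and one label index. Each member of a triple also owns one index in each search group.

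Let $q^0(s)=4\arctan e^s$ be the separatrix of the pendulum, and put
$$\mathfrak m(\Omega,\beta)=\frac i\Omega\int_{\mathbb R}e^{i\Omega s}\frac{d}{ds}e^{i\beta(q^0(s)-\pi)}\,ds .$$
For $\beta\neq0$ this is a real-analytic function of $\Omega\ne0$, real-valued and not identically zero.

**Lemma 2.1.** *For almost every $h_0$, the matrix $A$ is invertible, and there are vectors $v$ and $u_i$ $(i\in X\cup Y)$ supported on the active indices, and a Diophantine $\Omega\in\mathbb R^4$, with the following properties.*

*(a) The active components of $v$ are positive, and $\omega\cdot v=\omega\cdot u_i=u_i\cdot Av=0$.*

*(b) The matrix $G_{ii'}=u_i\cdot Au_{i'}$ has non-zero principal minors. Moreover $G_{xx},G_{yy}=\pm1$, $G_{xy}=0$, and $\mathfrak m(\Omega_i,G_{ip}/G_{pp})\neq0$ for each rotor $i$ and pendulum $p$.*

*(c) Let $\emptyset\ne S\subset\{x,y\}$, and let $D$ be $\{1,2\}$ or $\{3,4\}$. Let $h_S$ be the function on $\mathbb R^n/\langle u_i\rangle_{i\in S}$ given by the critical value of $h_0$ along $\langle u_i\rangle_{i\in S}$. On the plane spanned by the $u_i$, $i\in D$, it has a non-degenerate critical point at $0$, and $\Omega_D$ is not isotropic for the inverse Hessian. For no real $l\neq0$ does the $n$-jet of $l\cdot\nabla h_S$ vanish along both (real or complex) branches of $\{h_S=0\}$ in this plane.*

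*Proof.* For almost every $A$, its restriction to the active part of $\omega^\perp$ is non-degenerate. Choose $v$ in this space, positive and not isotropic. Its $A$-orthogonal there is non-degenerate and has dimension at least six. In it, choose $u_x,u_y$ orthonormal up to sign and the other $u_i$ generic. Then choose $\Omega$ generic. These choices depend only on $(\omega,A)$, and give everything but the last sentence of (c).

That condition fails on an algebraic set of higher order coefficients, so one example suffices. Let $\Pi=\langle u_i\rangle_{i\in S\cup D}$, and let $\ell_2,\ell_3,\dots$ be a basis of the linear forms vanishing on $\Pi$. Add $\sum_j\ell_j(I)\pi(I)^j$ to the quadratic part of $h_0$, with $\pi$ a generic linear form. The branches lift to lines directed by vectors $e_\pm$, along which
$$\nabla h_0(se_\pm)=\omega+sAe_\pm+\sum_js^j\pi(e_\pm)^j\ell_j .$$
If both jets vanish, then $l\in\Pi$ and $l\cdot Ae_\pm=0$. So $l\in\langle u_i\rangle_{i\in S}$, which means $l=0$ in the quotient. ∎

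We also fix rational vectors $\tilde v,\tilde u_i,\tilde\omega$, supported on the active indices and $\eta$-close to $v$, $u_i$ and the active part of $\omega$. There are countably many choices of these data and of $\eta$, so null sets may depend on them.

### 2.3. Existence of dominant resonances

For real $t$, define $\rho$, $K$ and $W$ by
$$\rho=e^{-\eta t},\qquad \rho K^{n_a+21/2}=t^{-6/5},\qquad W=\eta^{-1}K|\log\rho| .$$
Then $K\le\rho^{-1/18}$. When $t$ increases by one, these quantities change by factors $1+O(\eta)$.

A *trial* is a vector $s\in\mathbb Z^5$ with $1\le s_g\le\frac18\log_{10}K$. There are about $t^5$ trials, up to a constant factor. A trial determines lengths $L_j$. They equal $K$, $K^{1/2}$ and $1$ for active, control and label indices respectively. In the $g$-th search group they equal
$$K^{1/2}10^{2s_g},\qquad K^{1/2}10^{-s_g},\qquad K^{1/2}10^{-s_g}.$$
Fix an active index $j_0$ and put $\bar\omega=\omega/\omega_{j_0}$.

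**Lemma 2.2.** *For almost every $\omega$ and every large integer $t$, there are a trial and three vectors $k_i\in\mathbb Z^n$, indexed by $X$ if $t$ is even and by $Y$ if $t$ is odd, such that:*

*(i) $k_i/K=u_i+O(\eta)$. The control component owned by $i$ lies in $[K^{1/2},(1+\eta)K^{1/2}]$, and the other control components have modulus at most $\eta K^{1/2}$. The search components have modulus at most $2L_j$. The label component owned by $i$ is $1$, and the other label components are $0$.*

*(ii) $|k_i\cdot\bar\omega|\le\eta\rho K$.*

*(iii) If $l\in\mathbb Z^n$ satisfies $|l_j|\le\eta^{-2}L_j$ for all $j$ and $|l\cdot\bar\omega|\le\eta^{-3}\rho K$, then $l$ is an integer combination of the $k_i$.*

*Proof.* Drop the coordinate $j_0$ and regard $\bar\omega$ as uniformly distributed on $\mathbb R^{n-1}/\mathbb Z^{n-1}$. Write $\|\cdot\|$ for the distance to $\mathbb Z$.

Let $B_{i,s}\subset\mathbb Z^{n-1}$ be the following box. Its active components are within $\eta K$ of those of $K\tilde u_i$. Its control and label components are as in (i). Its search components lie in $[L_j,2L_j]$ if $i$ owns $j$, and in $[-L_j/10,L_j/10]$ otherwise.

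Let $Z_s$ be the number of triples $(k_i)\in\prod_iB_{i,s}$ with $\|k_i\cdot\bar\omega\|\le\eta\rho K$ for each $i$. Put $p=t^{-6/5}$. Because of the labels and the definition of $K$, we have $\mathbb EZ_s\asymp p^3$. This expectation is unchanged if we condition on all coordinates of $\bar\omega$ except the three labels of the triple.

Call $s$ *bad* if some $l\neq0$, vanishing on these three labels, satisfies $|l_j|\le\eta^{-5}L_j$ and $\|l\cdot\bar\omega\|\le\eta^{-5}\rho K$. This event has probability $O(p)$ and does not involve the three label coordinates. Let $Z_s'$ be $Z_s$ if $s$ is not bad, and $0$ otherwise. Then $\mathbb EZ_s'=(1-O(p))\mathbb EZ_s$. Also $Z'_s\le1$, since the difference of two solutions would make $s$ bad.

If $s\neq s'$, triples $(k_i)$ and $(k_i')$ taken from the corresponding boxes form six linearly independent vectors. Indeed, the labels reduce any relation to one among the differences $k_i-k_i'$. In a group where $s_g\neq s_g'$, each of the three lengths changes by a factor at least $10$, so the $3\times3$ block of these differences is diagonally dominant. The six numbers $k\cdot\bar\omega$ are therefore independent modulo $1$, and
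$$\mathbb E(Z_s'Z'_{s'})\le\mathbb E(Z_sZ_{s'})=\mathbb EZ_s\,\mathbb EZ_{s'} .$$
By Chebyshev's inequality,
$$\mathbb P\Big(\sum_sZ'_s=0\Big)=O\big((t^5p^3)^{-1}+p\big)=O(t^{-6/5}).$$
By the Borel–Cantelli lemma, for all large $t$ some $Z_s'$ equals $1$.

Restore the coordinate $j_0$ so that (ii) holds. Then (i) follows from $u_i\cdot\omega=0$. For (iii), subtract from $l$ the combination of the $k_i$ which cancels its three labels. The result is zero because $s$ is not bad. ∎

Thanks to the labels, two consecutive triples together form part of a basis of $\mathbb Z^n$.

### 2.4. Normal form statement

Let $R=\rho^{1/4}$, $\gamma_0=\rho^{9n}$ and $B=30n^2$. Let $U$ be the complex $\gamma_0$-neighborhood of the real cube $\{|I_j|\le\rho^{3/4}\}$. Treating $\bar z$ as an independent variable $w$, let $\mathcal D$ be the set where $|z_j|,|w_j|<R$ and $I=(z_jw_j)_j\in U$.

For $l\in\mathbb Z^n$, let $l_\pm$ be its positive and negative parts. Put $E_0=1$ and, for $l\ne0$,
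$$E_l(I)=\exp\Big(-\Big(\frac{l\cdot\nabla h_0(I)}{\gamma_0|l|}\Big)^2\Big).$$

**Proposition 2.3.** *For large $t$ there is a real symplectic embedding $\Phi$ of $\mathcal D$, close to the identity, such that*
$$H\circ\Phi=h(I)+\sum_{l\neq0}g_l(I)z^{l_+}w^{l_-}+O(e^{-1/\rho}),$$
*where on $U$*
$$|h-h_0|\le\rho^B,\qquad|g_l|\le\rho^BR^{-|l|}|E_l| .$$
*Let $N_0<|k|\le\rho^{-1/10}$, and let $b$ be the coefficient of $z^{k_+}\bar z^{k_-}$ in $H$. To first order, a variation $\dot b$ changes $h$ by $O(R^{|k|}|\dot b|)$, and changes $g_k$ by $E_k\cdot(\dot b+o(|\dot b|))$. Finally, $\Phi$, $h$ and $R^{|k|}g_k$ are $\rho^{-C}$-Lipschitz in $t$.*

*Proof.* Start on the larger domain defined by $(1+\rho)R$ and $2\gamma_0$. The Birkhoff transformation $\Phi^0=\mathrm{id}+O_2$ gives $H\circ\Phi^0=h_0+f_0$, with $\|f_0\|=O(R^{N_0})$.

A bounded holomorphic function $f$ on such a domain expands as $\sum f_l(I)z^{l_+}w^{l_-}$. Cauchy's inequality for the torus action gives $|f_l|\le R^{-|l|}\|f\|$, where $R$ is the radius of the domain. Let $Ef$ be obtained by multiplying each $f_l$ by $E_l$.

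The functions $e^{-s^2}$ and $(1-e^{-s^2})/s$ are bounded on horizontal strips. So $Ef$, and the solution $\chi$ of $\{h_0,\chi\}=-(1-E)f$, are bounded by $\rho^{-C}\|f\|$ after shrinking the two parameters of the domain by a relative amount $\rho^3$.

Apply the time-one map of $\chi$ with $f=f_0$, set $Ef_0$ aside, and repeat with the new remainder $f_1$. At each step
$$\|f_{j+1}\|\le\rho^{-C}\|f_0\|\,\|f_j\|\le\rho\|f_j\| .$$
We make $\lfloor1/\rho\rfloor$ steps, and then one more with $f_j$ multiplied by the fractional part of $1/\rho$. The result is $h_0+Ef_*+O(e^{-1/\rho})$, with $f_*=f_0+O(\rho^{-C}\|f_0\|^2)$. This gives the bounds.

The map $f_0\mapsto f_*$ is holomorphic on a ball of radius $\rho^C$, so its derivative is the identity up to $O(\rho^{-C}\|f_0\|)$. Composition with $\Phi^0$ changes a monomial of degree $|k|$ by $O(|k|R\cdot R^{|k|})$, and $|k|R=o(1)$. The statement about $b$ follows.

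The construction is also holomorphic in $\gamma_0$, for relative variations of size $\gamma_0^2$. This gives the Lipschitz dependence on $t$. ∎

From now on, $(\theta,I)$ are the action-angle variables of this normal form.

### 2.5. A path to the origin

Write $I_j=e^{-2\sigma_j}$ and $|l|_\sigma=\sum\sigma_j|l_j|$, so that the modulus of $z^{l_+}\bar z^{l_-}$ is $e^{-|l|_\sigma}$. For the control index owned by $i$ we write $\sigma_j=w_iW/K^{1/2}$, and call $w_i\in[1,M]$ the *level* of $i$. The path alternates segments and junctions.

- On the *segment* number $t$, the scale runs from $t$ to $t+1$. The triple given by Lemma 2.2 at $t$ is *in use*. Its pendulum has level $1$, its rotors have level $P$, and the other three levels equal $M$. For search and label indices, $\sigma_j=\eta W/L_j$.

- At the *junction* between two segments, the scale is fixed and both triples are in use. We first lower the search and label weights to $5n|\log\rho|$. In the *middle part* we then move the levels along the polygonal line described in §4.3. Finally we raise the search and label weights to their next values.

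The active actions are $\rho\tilde v+\sum b_i\tilde u_i+b_0\tilde\omega$, subject to
$$h(I)=0,\qquad k_i\cdot\nabla h(I)=0\quad\text{for all }i\text{ in use}.\tag{2.1}$$
On a segment, the three remaining $b_i$ interpolate linearly between their values at the two junctions. By Lemma 2.1(a,b) and Lemma 2.2(i,ii), the implicit function theorem solves (2.1) with $b=O(\eta\rho)$. In particular the active actions are positive and of order $\rho$.

**Lemma 2.4.** *For almost every $h_0$ and large $t$, at every point of the junction we have $|l\cdot\nabla h_0|\ge\rho^{8n}$ for all $l$ with $|l|\le1/\rho$ outside the lattice of the six $k_i$.*

*Proof.* Let $I^*$ solve (2.1) for $h_0$, with all non-active actions equal to zero. The junction is within $O(\rho^{10n})$ of $I^*$. So it suffices to prove the bound $2\rho^{8n}$ at $I^*$.

Restrict $h_0$ to a small ball on which the rational data remain valid. Fix $l$ and the six $k_i$. The condition (ii) defines a convex set of $\omega$. The component $l^\perp$ of $l$ orthogonal to the $k_i$ has length at least $\prod|k_i|^{-1}\ge\rho$.

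Move $\omega$ at unit speed in the direction of $l^\perp$. Only the first equation of (2.1) is directly affected, so $I^*$ moves at speed $O(\rho)$. Hence $l\cdot\nabla h_0(I^*)=l^\perp\cdot\nabla h_0(I^*)$ has derivative at least $\rho/2$. The exceptional set thus has measure $O(\rho^{8n-1})$. There are $O(\rho^{-7n})$ choices of the seven vectors, and the Borel–Cantelli lemma applies. ∎

**Lemma 2.5.** *Almost surely, for large $t$, we have $|g_k|\ge\rho^{4|k|}$ wherever the vector $k=k_i$ is in use.*

*Proof.* Condition on all coefficients except the coefficient $b$ of Proposition 2.3. This fixes $h_0$ and the resonances. The coefficient $b$ is uniformly distributed in a disc of radius $\varepsilon/|k|!\ge\rho^{|k|/2}$.

On the path, $E_k=1+o(1)$. The path depends on $b$ through $h$, with derivative $O(\rho^{-C}R^{|k|})$, whereas $\nabla g_k=O(\rho^{B-9n}R^{-|k|})$. Both losses come from at most two Cauchy estimates on $U$, so their product is $o(1)$. For a fixed value of the path parameter, the map $b\mapsto g_k$ therefore has derivative $\mathrm{id}+o(1)$. Consequently $\mathbb P(|g_k|\le2\rho^{4|k|})=O(\rho^{7|k|})$.

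Along the path, $g_k$ is $\rho^{-C}R^{-|k|}$-Lipschitz. So it suffices to test $\rho^{-5|k|}$ parameter values. The resulting probabilities are summable in $t$. ∎

Let $\alpha_i=2|g_{k_i}|e^{-|k_i|_\sigma}$ be the *amplitude* of $k_i$.

**Proposition 2.6.** *Almost surely, for large $t$, the following estimates hold for $I$ in a complex ball of radius $e^{-O(\eta)W}$ around each point of the path, and $|\mathrm{Im}\,\theta|\le1/K$.*

*(a) $\alpha_i=e^{-(w_i+O(\eta))W}$ for the triple of a segment, on this segment and on the adjacent parts of the junctions. The same holds for all six $i$ in the middle part of a junction.*

*(b) The harmonic $\sum m_ik_i$, with the $k_i$ in use, is bounded by $\exp(-\sum|m_i|(w_i-O(\eta))W)$.*

*(c) All other harmonics, together with the remainder, sum to $O(e^{-MW/3})$.*

*Proof.* In case (a), the owned control index contributes $(w_i+O(\eta))W$ to $|k_i|_\sigma$. Each other index contributes $O(\eta)W$, and $\log|g_{k_i}|=O(\eta)W$. The lower bound on $|\sum m_ik_i|_\sigma$ needed for (b) uses only the control indices.

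For (c), note that $\sigma_j\ge\frac12|\log\rho|-O(1)$. So the harmonic $l$ is at most $|E_l|e^{-2|l|_\sigma/5}$, which disposes of $|l|_\sigma\ge MW$.

Let $|l|_\sigma<MW$, with $l$ outside the lattice in use. On a segment we have $|l_j|\le\eta^{-2}L_j$, so Lemma 2.2(iii) gives $|l\cdot\nabla h_0|\ge\rho$. At a junction we use Lemma 2.4. In both cases $|E_l|\le e^{-1/\rho}$, which is negligible. ∎

## 3. Transition tori near a resonance

### 3.1. Forced systems

Let $a>0$ be small. We use variables $(q,p)\in\mathbb R^{2\nu}$, with $\nu\in\{1,2\}$, and $(\theta,J)\in\mathbb R^d/\Gamma\times\mathbb R^d$. The model is
$$H_*=\varpi\cdot J+Q(J)+\sum_{j\le\nu}\varsigma_j\Big(\frac{p_j^2}2+\lambda_j^2(\cos q_j-1)\Big),\qquad\varsigma_j=\pm1,\quad\lambda_1=1\le\lambda_2\le\frac2{\lambda_0}.$$
Here $Q$ is the quadratic part of one of the functions $h_S$, and it is non-degenerate. The angle $q_1$ corresponds to a pendulum $\mathsf p\in S$.

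There are two or four rotor angles $\varphi_i=\theta_i+\beta_i\cdot q$. The $\theta_i$ are part of a system of angular coordinates on $\mathbb R^d/\Gamma$. One pair $D$ of rotors is called *leading*.

A *forced system* is a Hamiltonian
$$H=H^0(q,p,J)+\sum_i\mu_iH^i(q,p,J,\varphi_i)+H'(q,p,J,\varphi)+H''(q,p,J,\theta)$$
on a fixed large domain in $(p,J)$, with the following properties.

**(F1)** $H$ is invariant under $q_1\mapsto q_1+2\pi$ combined with a translation of $\theta$. The lattice $\Gamma$ and its dual have bases of length at most $1/a$. We have $|\varpi|\le1/a$, and the frequency of $\theta_i$ under $\varpi$ is $\Omega_i$. The $\beta_i$ are bounded, and $\beta_{i1}$ is $\delta$-close to $G_{i\mathsf p}/G_{\mathsf{pp}}$.

**(F2)** In $C^r$ norm, $H^0-H_*$ and $H^i-\cos\varphi_i$ are $\delta$-small, $H'=O(a^{2P-4})$, and $H''=O(a^{P^2/2})$. Moreover $0\le\mu_i\le a^{P-2}$, and $\mu_i\ge a^P$ for $i\in D$.

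**(F3)** Let $h_c(J)$ be the value of $H^0$ at its equilibrium near $q=p=0$. Then $h_c(0)=0$ and $\nabla h_c(0)=\varpi$. The derivatives of order at most $3n$ of $\hat h(J)=a\,h_c(J/\sqrt a)$ are $\delta$-close to those of $h_S$ at the origin. In these coordinates, $d\theta_i$ is $\delta$-close to $u_i$.

When $\nu=2$, the constant $\delta$ is taken small also in terms of $\lambda_0$. Below, $o(1)$ denotes a quantity which tends to zero with $\delta$ and $a$. Since $r$ is as large as we like, we do not record finite losses of derivatives.

An invariant torus in $\{H=0\}$ is *admissible* if its frequency is $(a^{5nP},\tau)$-Diophantine and its linearizing parametrization is $a^3$-close in $C^\kappa$ to the flat torus formed by the equilibrium of $H^0$ at $J=0$.

**Proposition 3.1.** *Let $\delta$ and $a$ be small enough. A forced system has an admissible torus, which even satisfies the definition with $a^{4nP+C}$ and $a^4$ in place of $a^{5nP}$ and $a^3$. Admissible tori are whiskered. If (I) holds, they are all equivalent.*

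### 3.2. Classical tools

**(T1) Normal hyperbolicity** [Fe, HPS, E, DLS08]. A $C^r$-small perturbation of $H_*$ has a locally invariant normally hyperbolic manifold $N$, which contains every orbit staying near $\{q=p=0\}$ with $J$ in the domain. The manifolds $W^{u,s}(N)$ are coisotropic, their strong leaves are their characteristics, and $H$ is constant on each leaf. The manifold $N$ and compact pieces of the leaves are close to those of $H_*$. They depend smoothly on parameters, derivatives in the parameters included.

By Moser's argument, $N$ has exact symplectic coordinates $(\theta,J)$. With fixed cut-offs, these constructions commute with every translation of $\theta$ that preserves the perturbation.

The estimates are uniform in $\Gamma$ and $\varpi$. Indeed, one works on $\mathbb R^d$ with uniform norms, and $\varpi$ contributes only an isometric translation to the time-one map. In the Hamiltonian restricted to $N$, the term $H''$ contributes $O(|\varpi|\,\|H''\|)$. The other terms involve only angles with bounded frequencies.

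Let $L=\{J=c+du\}\subset N$ be a nearly flat Lagrangian graph. The union $W^u(L)$ of its unstable leaves is a Lagrangian graph over $0\le q_1\le\pi+1$, $|q_2|\le1$. Its generating function is $c\cdot\theta$ plus a periodic function, and depends smoothly on $(c,u)$. The same holds for $W^s(L)$, issuing from $q_1=2\pi$, over $\pi-1\le q_1\le2\pi$. We call $c$ the *class* of $L$.

**(T2) Inclination lemma** [S]. If a disc meets $W^u(N)$ transversally at a point of the leaf of $z\in N$, its backward iterates approach the local stable leaves of the backward iterates of $z$. A whiskered torus is minimal. Hence $T\to T'$ whenever $T\subset N$ and $W^s(T')$ meets $W^u(N)$ transversally at a point of $W^u(T)$. As $W^s(T')$ is Lagrangian, this transversality means that it shares no non-zero tangent vector with the unstable leaf.

**(T3) KAM theorem** [Pö]. Let $\bar h$ be analytic on a ball, with bounded and boundedly invertible Hessian and injective gradient. Given $k$, there are $k'$ and $C$ with the following property. If $\gamma$ is small and $\|f\|_{C^{k'}}\le\gamma^C$, there are functions $h^*(c)$ and $u(\theta,c)$, defined on a smaller ball, with $h^*-\bar h$ and $u$ at most $\gamma$ in $C^k$ norm. Whenever $\nabla h^*(c)$ is $(\gamma,\tau)$-Diophantine, the graph $T_c=\{J=c+\partial_\theta u\}$ is invariant for $\bar h+f$ and has energy $h^*(c)$. Its flow is conjugate to the linear flow $\nabla h^*(c)$ by a map $\gamma$-close to the identity in $C^k$. The constants do not depend on the linear part of $\bar h$.

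**(T4) Sublevel sets** [R]. If $|f^{(j)}|\ge b$ on an interval, with $j\geq1$, then $\{|f|\le\epsilon\}$ has measure $O((\epsilon/b)^{1/j})$ in this interval.

### 3.3. Proof of Proposition 3.1

**Step 1. Averaging.** By (T1),
$$H|_N=h_c(J)+F+O(a^{P^2/2-1}),$$
where $F=O(a^{P-2})$ depends only on $J$ and the $\theta_i$. Put $J=aJ'$ with $|J'|\le1$, and divide by $a$. The Hamiltonian becomes $\varpi\cdot J'+O(a)$.

Since $\Omega$ is Diophantine, each averaging step over the $\theta_i$, with the constant frequency $\Omega$, reduces the part depending on them by a factor $O(a)$. After $P^2$ steps we have exact symplectic coordinates on $\{|J|\le a\}$ in which
$$H|_N=\bar h(J)+O(a^{P^2/3}).\tag{3.1}$$
The change of coordinates is $O(a^{P-C})$-close to the identity, and $\bar h-h_c=O(a^{P-C})$. These bounds hold in $C^k$ for any $k$ depending only on $n$. To first order in $\mu_i$, a new flat graph $\{J=c\}$ is the old graph $J=c-\mu_i(\Omega_i^{-1}\cos\theta_i+o(1))\,d\theta_i$.

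An admissible torus lies in $N$. It is isotropic, as is any quasi-periodic torus in an exact symplectic manifold, so it is whiskered. Along it, $J$ solves a cohomological equation with right-hand side $O(a^{P^2/3})$. Hence it is a graph $J=c+du$, with
$$\|u\|_{C^{\kappa/2}}=O(a^{P^2/4}).\tag{3.2}$$

**Step 2. Tori on every fibre.** On $\{|J|\le a^2\}$, replace $\bar h$ by its Taylor polynomial of order $P^2$ and rescale to the unit ball. Pass to a sublattice of $\Gamma$ which is nearly cubic, with side $a^{-C}$, and rescale the angles. This costs only factors $a^{-C}$. Then (T3) applies with $\gamma=a^{4nP}$.

The tori $T_c$ satisfy (3.2). They descend to $\mathbb R^d/\Gamma$, because a deck translate of $T_c$ is an invariant graph with the same class, and therefore coincides with $T_c$ by the argument giving (A.1) below.

Let $\Pi_D$ be the plane spanned by the $d\theta_i$, $i\in D$. A *fibre* is the intersection of $\{h^*=0\}$ with a translate of $\Pi_D$. It is a regular curve, since $\Omega_D\neq0$. We claim:

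$(*)$ *In $\{|c|\le a^{5/2}\}$, every arc of a fibre of length $a^{P+1}$ contains the class of a torus $T_c$.*

Consider first the corresponding level curves of $h_c$, in the variables of $\hat h$. By (F3) and Lemma 2.1(c), the restriction of $\hat h$ to the plane has a non-degenerate critical point at distance $O(\sqrt a)$. In Morse coordinates (complex conjugate ones in the definite case), the curve is $\xi_1\xi_2=E$ with $|E|\asymp a$. Put $\xi_1=\sqrt E\,\zeta$ and $\xi_2=\sqrt E/\zeta$.

Let $l$ be a unit vector. Along the curve, $l\cdot\nabla\hat h$ is a Laurent polynomial in $\zeta$ of degree at most $n$, up to an error $O(a^{(n+1)/2})$ in $C^{2n}$. By Lemma 2.1(c), the Taylor coefficient of some $\xi_1^j$ or $\xi_2^j$, with $j\le n$, is bounded below. So the coefficient of $\zeta^j$ or $\zeta^{-j}$ is at least a constant times $a^{j/2}$.

It follows that, at each point, some derivative of order at most $2n$ of $l\cdot\nabla h_c$ along the curve has modulus at least $a^n$. The same holds for $h^*$ along a fibre, since $h^*-h_c=O(a^{P-C})$ in $C^{3n}$. By (T4), the non-Diophantine points of the arc have measure at most
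$$a^{-C}\sum_{l\in\mathbb Z^d\setminus\{0\}}(\gamma|l|^{-\tau})^{1/2n}=O(a^{2P-C}).$$
This proves $(*)$. A torus with $c=O(a^{P-C})$ gives the first assertion of the proposition.

**Step 3. The splitting function.** Let $T,T'$ be tori of zero energy satisfying (3.2), with classes $c,c'$. Let $\Delta$ be the difference of the generating functions of $W^u(T)$ and $W^s(T')$ on the section $q_1=\pi$. At a critical point of $\Delta$, all momenta other than $p_1$ agree. So does $p_1$, by conservation of energy. Critical points are therefore heteroclinic points.

The whiskers of the flat graphs of Step 1 depend smoothly on the $\mu_i$. At $\mu=0$ they are invariant under all translations of $\theta$. The first order term in $\mu_i$ is invariant under the translations fixing $\theta_i$. Hence, in $C^2$ norm,
$$\Delta=(c-c')\cdot\theta+\Delta_0(q_2)+\sum_i\mu_i\Delta_i(q_2,\theta_i)+O(a^{2P-C}).\tag{3.3}$$
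When $\nu=1$, the variable $q_2$ is omitted.

For $H_*$ we have $\Delta_0=8\varsigma_2\lambda_2(1-\cos(q_2/2))$. The linearized Hamilton–Jacobi equation is solved by integrating $\cos\varphi_i$ along the whiskers, in the sense of Abel. Along the loop,
$$\varphi_i(s)=\varphi_i(0)+\Omega_is+\beta_{i1}(q^0(s)-\pi).$$
So, for the model,
$$\Delta_i(0,\theta_i)=-\mathfrak m(\Omega_i,\beta_{i1})\cos(\theta_i+\pi\beta_{i1}),$$
and the coefficient is non-zero by Lemma 2.1(b). By (T1) and Step 1, the true $\Delta_0$ and $\Delta_i$ are $o(1)$-close in $C^2$ to those of the model.

Change the sign of $\Delta$ if necessary, so that $\Delta_0$ has a maximum near $0$. Let $\mathcal B$ be the part of the section where $|q_2|\le1$ and, for $i\in D$, the angle $\theta_i$ is within distance $1$ of the maximum of its cosine. The other angles are unrestricted.

Suppose that $c-c'\in\Pi_D$ and $|c-c'|=O(a^{P+1})$. Then $\Delta$ is single-valued on $\mathcal B$. At a maximum point we have $q_2=o(1)$, because $\Delta_0$ dominates. Varying one leading angle at a time, and using $\mu_i\ge a^P$, we see that each leading angle is $o(1)$-close to the center of its interval. So all maximum points are interior.

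**Step 4. Transversality.** Consider a critical point located as in Step 3. Let $V$ be tangent there both to the unstable leaf and to $W^s(T')$. The Hamiltonian vector field $X_H$ is tangent to both whiskers. Choose $\beta=O(|V|)$ so that $V'=V-\beta X_H$ has no $q_1$-component. Then $V'$ projects into the kernel of the Hessian of $\Delta$, and $|V'|=O(a^{-1}|V|)$.

By (3.3), the $q_2$-row of the Hessian gives $V'_{q_2}=o(|V|)$. The row of a leading angle then gives $V'_{\theta_i}=o(|V|)$.

For $H_*$, the angle $\theta$ is constant on the leaves, so $V_{\theta_i}=o(|V|)$. Since $\dot\theta_i=\Omega_i+o(1)$, we get $\beta=o(|V|)$, and hence $V_q=o(|V|)$. The leaf is a graph over $q$, so $V=0$.

By (T2), $T\to T'$. Exchanging the two tori, we obtain:

$(**)$ *If $c-c'\in\Pi_D$ and $|c-c'|=O(a^{P+1})$, then $T\sim T'$.*

**Step 5. Conclusion.** Take $T=T'=T_c$. By (I), $\Delta$ has finitely many maximum points in $\mathcal B$. So its value at one of them exceeds its maximum on the boundary of a small ball around that point.

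If $c'$ is close enough to $c$ and $T_{c'}$ has zero energy, the splitting functions of $(T_c,T_{c'})$ and $(T_{c'},T_c)$ still have interior maxima in this ball. Step 4 applies to these points, so $T_c\sim T_{c'}$.

To each point $c$ of the connected set $\{h^*=0,\ |c|\le2a^3\}$, assign the equivalence class of a torus $T_{c'}$ with $c'$ on the fibre of $c$ and $|c-c'|\le a^{P+1}$. This is well defined by $(*)$ and $(**)$.

The assignment is locally constant. Indeed, let $c_j\to c$. The Diophantine condition is closed, so a subsequence of the $c'_j$ converges to a valid choice $c'$ for $c$. Then $T_{c'_j}\sim T_{c'}$ for large $j$ in this subsequence.

The assignment is therefore constant. Finally, by $(*)$ and $(**)$, every admissible torus is equivalent to one of these $T_{c'}$. ∎

## 4. Proof of Theorem B

### 4.1. Forced systems along the path

We call $k_i\cdot\nabla h/K$ the *frequency* of $k_i$. It vanishes on the path. We shall move the base point $I_*$ slightly, so as to give each rotor in use a prescribed frequency of size $O(\sqrt{\alpha_x}+\sqrt{\alpha_y})$. This does not affect Proposition 2.6.

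A resonance is *off*, relative to a pendulum of level $w$, if its level is at least $P^2w$. We translate the angles so as to absorb the phases of the harmonics $k_i$.

Two types of forced systems occur, together with those obtained by exchanging $X$ and $Y$. In both types, $a$ and $w$ denote the amplitude and level of the pendulum $\mathsf p$. The leading rotors have level $Pw+O(\eta)$. Unless stated otherwise, each other rotor is either off or has level at least $Pw-O(\eta)$. The rotors which are not off have frequency $\sqrt a\,\Omega_i$.

**Type I.** Either $y$ is off and $\mathsf p=x$, or $\alpha_y/\alpha_x\in[\lambda_0^2/4,4/\lambda_0^2]$ and $\mathsf p$ is the weaker pendulum.

Put $I=I_*+\sqrt a\,\tilde I$ and $\theta=\Theta/K$, and divide $H$ by $a$. On the universal cover, take linear symplectic coordinates in which the $q_j$ are the pendulum angles $k\cdot\theta$, and the directions of $J$ are $A$-orthogonal to the pendulum vectors. Distribute the terms as follows:

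- $h$ and the harmonics in the lattice of the pendula form $H^0$;
- the harmonics involving exactly one rotor $i$, with coefficient $\pm1$, form $\mu_iH^i$;
- the other harmonics in the lattice of the resonances which are not off form $H'$;
- everything else forms $H''$.

Proposition 2.6, Cauchy's estimates and Lemmas 2.1–2.2 give (F1) and (F2). The errors in $H^0$ and $H^i$ are $O(\eta)$. Note that $\sqrt a$ is much smaller than the radius in Proposition 2.6, and that $K^C\le1/a$.

**Type II.** Here $\lambda^2:=\alpha_y/\alpha_x\le\lambda_0^2$ and $\mathsf p=y$.

First scale with $\alpha_x$, and apply (T1) to the pendulum $x$ alone, treating $k_y\cdot\theta$ as one of the angles. Regard $\lambda^2$ and the rotor amplitudes as parameters. Attach each harmonic to the weakest resonance it involves.

By the smoothness and equivariance in (T1), the Hamiltonian on $N$ is the sum of:

- a function of the actions;
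- $\lambda^2$ times a function close to $\pm\cos(k_y\cdot\theta)$;
- for each rotor, its amplitude times a function close to $\cos\varphi_i$;
- terms quadratic in the rotor amplitudes, and the remainder.

The second and third kinds of terms depend only on the actions, on $k_y\cdot\theta$ and on their own rotor angle. The errors are $O(\lambda_0^2+\eta)$. Dividing the actions by $\lambda$ and the Hamiltonian by $\lambda^2$, we get a system on $N$ satisfying (F1) and (F2), with $\nu=1$ and $S=\{x,y\}$.

When $w_x=1$ and $w_y=2P^2$, we also allow the rotors $1,2$ to have any level in $[P,M]$, with frequencies $\sqrt{\alpha_x}\,\Omega_i$. In that case we remove them on $N$ before the last rescaling, by $M$ averaging steps as in Step 1. This is possible because the frequencies of $y,3,4$ are $O(\alpha_x)$ in the scale of $x$. The averaging is smooth in the parameters and equivariant. So it preserves the form above, with relative changes $O(\alpha_x^{P-C})$.

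An admissible torus of this inner system is whiskered for $H$. Property (I) passes to the inner system, because the inner whiskers lie in those of $H$. Equivalence passes back from $N$ to the whole space, by continuity of the strong stable leaves.

**Verification of (F3).** We choose $I_*$ so that $h_c$ vanishes and its derivatives along the resonances in use have the prescribed values. These values are zero for the pendula. The Jacobian of this problem is that of (2.1), so $I_*$ exists and varies continuously. On segments, its free coordinates are interpolated between their values at the junctions.

Consider the equilibrium equations for the part of $H$ which involves only the pendula. Divide each equation $\partial_{q_j}H=0$ by the corresponding amplitude. The resulting system is regular on a ball of radius $e^{-O(\eta)W}$ in the unscaled actions. So the equilibrium value differs from the critical value of $h$ along the pendulum directions by $O(e^{-W/2})$, in $C^{3n}$.

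This value is unchanged by the reduction to $N$. Averaging the rotors $1,2$ adds a function of size $\alpha_x^{P-C}$ which is smooth at scale $\alpha_x^2$, and this is also negligible in $C^{3n}$. Since $h-h_0$ is small in $C^{3n}$ and $k_i/K=u_i+O(\eta)$, condition (F3) follows.

**Lemma 4.1.** *Assume (I). Along a part of the path covered by overlapping systems with the same set $S$, all admissible tori are equivalent.*

*Proof.* The coordinates and the flat reference torus vary continuously. So the torus of Proposition 3.1, which satisfies the definition with room to spare, remains admissible at nearby points of the path.

Two systems at the same point differ in one of the following ways:

- in the choice of the leading pair;
- in the choice of $\mathsf p$, when $\alpha_x=\alpha_y$;
- in whether a rotor which is off is put in $H''$;
- in whether the stronger pendulum is reduced, when $\lambda\asymp\lambda_0$.

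In each case the reference tori agree up to $O(a^{P-C})$ and a linear reparametrization with bounded distortion. The torus of Proposition 3.1 for one system is thus admissible for the other. We conclude by Proposition 3.1 and connectedness. ∎

### 4.2. Capture and release of a pendulum

It remains to change the set $S$. Consider the point of a junction where
$$w_x=1,\qquad w_1=w_2=P,\qquad w_y=2P^2,\qquad w_3=w_4=2P^3 .$$
Two systems are defined there. The *outer* one has type I, with $S=\{x\}$ and leading pair $\{1,2\}$. The *inner* one has type II, with $S=\{x,y\}$ and leading pair $\{3,4\}$.

**Proposition 4.2.** *Some admissible torus of the outer system is equivalent to an admissible torus of the inner system.*

*Proof.* Let $a=\alpha_x$, so that $\lambda=a^{P^2-1/2+O(\eta)}$. Use on $N$ the averaged coordinates of the type II construction. In these coordinates $H|_N=\bar h(J)+O(\lambda^2)$, so they can serve in Step 1 for the outer system. Denote by $y$ the angle of the weak pendulum.

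Let $T'$ be an admissible torus of the inner system. Over $|y|\le1$, its whiskers inside $N$ are graphs $L^{u,s}=\{J=c'+dw^{u,s}\}$, where $c'=O(a^{P-C})$ and, in $C^4$ norm,
$$w^{u,s}=\pm\lambda\big(4\varsigma(1-\cos(y/2))+o(1)\big)+O(\lambda a^P),\qquad\varsigma=\pm1 .$$
The term $o(1)$ depends only on $y$.

By $(*)$, the outer system has an admissible torus $T$ whose class $c$ satisfies $c-c'\in\Pi_D$ and $|c-c'|=O(a^{P+1})$. As in (3.2), it is the graph of $c+du$ with $u=O(\lambda^2a^{-CP})=O(\lambda a^P)$.

Let $\Delta$ be the splitting function of $W^u(T)$ and $W^s(L^s)\subset W^s(T')$, along the loop of the pendulum $x$. Let $\Delta^0$ be the function (3.3) for the flat graphs $c,c'$, with the terms involving $y,3,4$ and the remainder removed from $H$. It depends only on $\theta_1$ and $\theta_2$.

To first order, changing a graph in $N$ by $dw$ changes the generating function of its whisker by $w$ composed with the projection along the leaves. Since $G_{xy}=0$, this projection shifts $y$ by a constant $o(1)$, up to $O(a^{P-C})$. Hence, in $C^2$ norm,
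$$\Delta=\Delta^0(\theta_1,\theta_2)+\lambda\big(4\varsigma(1-\cos(y/2))+o(1)\big)+O(\lambda a^{P-C}),\tag{4.1}$$
where again $o(1)$ depends only on $y$. The splitting function of $W^u(L^u)$ and $W^s(T)$ has the same form.

Change the sign so that the term in $y$ has a maximum near $0$, and maximize over $\mathcal B\cap\{|y|\le1/2\}$. As in Step 3, the maximum is interior. It has $y=o(1)$, and the leading angles are close to their centers. This gives heteroclinic points in both directions.

For the connection from $T$ to $T'$, Step 4 applies to $N$ without change, since $\lambda\ll a^P$. Thus $T\to T'$.

For the connection from $T'$ to $T$, we apply (T2) to the normally hyperbolic manifold of the inner system, viewed in the whole space. Its unstable leaves have dimension two: each is the union of the leaves of $N$ over an inner leaf. A tangent vector $V$ to such a leaf satisfies
$$|V|\asymp|V_{q_1}|+|V_y|,\qquad V_{\theta_1}=O(|V_y|)+o(|V|).$$
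Suppose that $V$ is also tangent to $W^s(T)$, and form $V'=V-\beta X_H$ as in Step 4. By (4.1), the $y$-row of the Hessian gives $V'_y=o(|V|)$. As $\dot y=o(1)$, we get $V_y=o(|V|)$. The $\theta_1$-row then gives $\beta=o(|V|)$, and so $V=0$. Thus $T'\to T$. ∎

### 4.3. Crossing a junction

We describe the middle part of a junction from $X$ to $Y$. Write the levels as $(w_x,w_y,w_{12},w_{34})$. The two rotors of a pair always have the same level.

We start at $(1,M,P,M)$. The rotors $1,2$ have frequencies $\sqrt{\alpha_x}\,\Omega_i$, and the rotors $3,4$ have frequencies $\sqrt{\alpha_y}\,\Omega_i$.

1. Move to $(1,2P^2,P,2P^3)$. The system has type I with $S=\{x\}$, as on the preceding segment and during the first part of the junction.
2. Pass to $S=\{x,y\}$ by Proposition 4.2.
3. Raise $w_{12}$ to $M$. The system has type II, with the rotors $1,2$ averaged out. At the end they are off.
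4. Change the frequencies of the rotors $1,2$ continuously to $\sqrt{\alpha_y}\,\Omega_i$, and then lower $w_{12}$ to $2P^3$. The system has type II.
5. Lower $w_y$ to $1$, keeping $w_{12}=w_{34}=Pw_y$. All rotors have frequencies $\sqrt{\min(\alpha_x,\alpha_y)}\,\Omega_i$. Whatever the ratio $\alpha_y/\alpha_x$, one of the following applies: type I with $\nu=2$, type II, or type II with $x$ and $y$ exchanged. Their ranges overlap.

The weakest pendulum used has level $2P^2$, and $M/3>2P^4$. So the remainder of Proposition 2.6(c) always satisfies (F2).

We have reached the levels $(1,1,P,P)$, where either pair of rotors may be taken as leading. This state is symmetric in $X$ and $Y$. We now run the five stages backwards, with $X$ and $Y$ exchanged. We arrive at $(M,1,M,P)$, in a system of type I with $S=\{y\}$. This system continues through the last part of the junction and along the next segment.

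*Proof of Theorem B.* Lemmas 2.1, 2.2, 2.4 and 2.5 hold almost surely, for almost every $\omega$. Assume (I), and let $t_0$ be large. Let $T_t$ be an admissible torus at the beginning of the segment number $t\ge t_0$.

By Lemma 4.1, Proposition 4.2 and the five stages above, $T_t\sim T_{t+1}$. The active actions on $T_t$ are of order $\rho=e^{-\eta t}$, and the other actions are smaller. So these tori avoid the origin and converge to it. ∎

## Appendix A. Proof of Theorem C

Suppose that (I) fails for $H$, at a homoclinic point $z$ of a torus $T\subset N$ of dimension $d\le n-1$. We may take $N$ to be a small neighborhood of $T$ in the normally hyperbolic manifold.

Choose a small flow box just upstream of the section at $z$. We require that it miss a neighborhood of $N$ and the forward orbits of the stable germ. We also require that the backward orbits of the unstable germ cross it only once. This is possible because the orbit of $z$ accumulates only on $T$.

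Next choose $m=n+2$ distinct critical points $z_1,\dots,z_m$ of $\Delta$, very close to $z$ and with equal values. The section has dimension $n-1$. So the $1$-jets at these points, modulo a common additive constant, form a space of dimension $mn-1$. Let $f_1,\dots,f_{mn-1}$ be smooth functions whose jets form a basis of this space.

A perturbation $\chi$ supported in the box changes the generating function of the unstable germ, to first order, by $-\int\chi\,dt$. We can therefore find smooth $\chi_j$ such that the family $H+\sum s_j\chi_j$ satisfies $\partial_{s_j}\Delta=f_j$ at $s=0$. This family does not change the dynamics on $N$.

Let $\vartheta>0$ be small. Approximate the $\chi_j$ in a high $C^k$ norm by real polynomials $P_j$ vanishing to order three at the origin. Let $\tilde H$ be close to $H$, and consider the family $\tilde H+\sum s_jP_j$ for small $s$. By persistence of $N$ and of its leaves, two facts hold:

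- the $s$-derivative of the Hamiltonian restricted to $N$ is at most $\vartheta$;
- the splitting function of a Lagrangian graph close to $T$ depends smoothly on the graph and on $s$, and its $s_j$-derivative is $\vartheta$-close to $f_j$.

Call $s$ *bad* if this Hamiltonian has a torus $C^\kappa$-close to $T$, with the same Diophantine constants, whose splitting function has critical points near $z_1,\dots,z_m$ with equal values.

Let $s,s'$ be bad. Write their tori as graphs $c+du$ and $c'+du'$ in a Weinstein chart of $T$ in $N$. Put $w=u'-u$, normalized to have mean zero. Subtracting the two Hamilton–Jacobi equations, we find that the derivative of $w$ along the flow of the first torus is a constant plus
$$O\big(\vartheta|s-s'|+|c-c'|+|dw|^2\big).$$
Solving this cohomological equation loses $\ell=\tau+n+1$ derivatives. By interpolation,
$$\|w\|_{C^5}\le C_1\big(\vartheta|s-s'|+|c-c'|+\|w\|_{C^5}\|w\|_{C^{2\ell+7}}\big).\tag{A.1}$$
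The last term can be absorbed, since both tori are close to $T$.

The constant $C_1$ is polynomial in the inverse of the Diophantine constant. For $s=s'$ and $c=c'$, inequality (A.1) thus also gives the uniqueness used in Step 2, in view of (3.2).

Now subtract the conditions on the $1$-jets at the critical points $\hat z_i$ and $\hat z_i'$ corresponding to $s$ and $s'$. By the choice of the $f_j$ and (A.1),
$$|s-s'|\le C_2\Big(\vartheta|s-s'|+|c-c'|+\sum_i|\hat z_i-\hat z_i'|\Big),$$
where $C_2$ does not depend on $\vartheta$. Take $\vartheta<1/(2C_2)$. The bad set is then a Lipschitz image of a subset of $\mathbb R^{d+m(n-1)}$. Since $d+m(n-1)<mn-1$, it has measure zero.

The $P_j$ involve finitely many monomials, and the corresponding coefficients in (1.2) have an absolutely continuous law. By Fubini's theorem, the Hamiltonians which have a configuration close to $(H,T,z_1,\dots,z_m)$ form a set of probability zero. This set is measurable, being a projection of a Borel set.

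Finally, fix rational Diophantine constants, and rational times and sizes of local whiskers specifying the two germs. The corresponding configurations form a separable metric space, which is therefore covered by countably many such neighborhoods. There are countably many choices of the rational data, so (I) fails with probability zero. ∎

## References

[A61] V. I. Arnold, The stability of the equilibrium position of a Hamiltonian system of ordinary differential equations in the general elliptic case, *Soviet Math. Dokl.* 2 (1961).

[A64] V. I. Arnold, Instability of dynamical systems with several degrees of freedom, *Soviet Math. Dokl.* 5 (1964).

[A94] V. I. Arnold, Mathematical problems in classical physics, in *Trends and Perspectives in Applied Mathematics*, Springer, 1994.

[BC] P. Bernard, G. Contreras, A generic property of families of Lagrangian systems, *Ann. of Math.* 167 (2008).

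[BFN] A. Bounemoura, B. Fayad, L. Niederman, Double exponential stability for generic real-analytic elliptic equilibrium points, arXiv:1509.00285.

[CY] C.-Q. Cheng, J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, *J. Differential Geom.* 67 (2004).

[D] R. Douady, Stabilité ou instabilité des points fixes elliptiques, *Ann. Sci. École Norm. Sup.* 21 (1988).

[DLS08] A. Delshams, R. de la Llave, T. M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, *Adv. Math.* 217 (2008).

[DLS16] A. Delshams, R. de la Llave, T. M. Seara, Instability of high dimensional Hamiltonian systems: multiple resonances do not impede diffusion, *Adv. Math.* 294 (2016).

[E] J. Eldering, *Normally Hyperbolic Invariant Manifolds: The Noncompact Case*, Atlantis Press, 2013.

[F] B. Fayad, Lyapunov unstable elliptic equilibria, *J. Amer. Math. Soc.* 36 (2023).

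[Fe] N. Fenichel, Asymptotic stability with rate conditions II, *Indiana Univ. Math. J.* 26 (1977).

[FPSS] B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, On the density of Lyapunov unstable elliptic equilibria, arXiv:2609.03722.

[GT] V. Gelfreich, D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, *Comm. Math. Phys.* 353 (2017).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[HSY] B. Hunt, T. Sauer, J. Yorke, Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces, *Bull. Amer. Math. Soc.* 27 (1992).

[KMV] V. Kaloshin, J. Mather, E. Valdinoci, Instability of resonant totally elliptic points of symplectic maps in dimension 4, *Astérisque* 297 (2004).

[M] J. Moser, On invariant curves of area-preserving mappings of an annulus, *Nachr. Akad. Wiss. Göttingen* (1962).

[MG] A. Morbidelli, A. Giorgilli, Superexponential stability of KAM tori, *J. Statist. Phys.* 78 (1995).

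[Pö] J. Pöschel, Integrability of Hamiltonian systems on Cantor sets, *Comm. Pure Appl. Math.* 35 (1982).

[R] H. Rüssmann, Invariant tori in non-degenerate nearly integrable Hamiltonian systems, *Regul. Chaotic Dyn.* 6 (2001).

[S] L. Sabbagh, An inclination lemma for normally hyperbolic manifolds with an application to diffusion, *Ergodic Theory Dynam. Systems* 35 (2015).

[Z] E. Zehnder, Homoclinic points near elliptic fixed points, *Comm. Pure Appl. Math.* 26 (1973).
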